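\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fbar}{\overline{\F}_q}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}

\theoremstyle{plain}
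\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}

\title{Nichols algebras and the count of quartic and quintic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number of quartic or quintic extensions of a global function field has a finite asymptotic expansion, with an error exponent that tends to $1/2$ as the field of constants grows. The method is to exchange the tensor algebra underlying this count for a finite dimensional Nichols algebra, and then to sieve out the difference.
\end{abstract}

Our goal is to describe the lower order terms in the count of quartic and quintic extensions of a global function field $K$. Let $\F_q$ be the field of constants of $K$. Write $N_d(K,n)$ for the number of isomorphism classes of degree $d$ extensions of $K$ with Galois group $S_d$ and discriminant divisor of degree $n$. For $d\le 5$ the main term, of size $q^n$, is known from work of Bhargava, Shankar and Wang \cite{BSW}. It is a long-standing problem, over number fields as well, to decide whether the remainder is a finite sum of power terms, up to an error of about the square root of the main term. We show that this is so over function fields with $q$ large.

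Quadratic extensions suggest how to proceed. Counting them is essentially counting reduced divisors, and
$$\sum_{D \text{ reduced}} x^{\deg D} \;=\; \Big(\sum_{D\ge 0} x^{\deg D}\Big)\cdot \prod_v \big(1-x^{2\deg v}\big).$$
The first factor completes the count to all effective divisors, and is a rational function. The second undoes the completion, and converges for $|x|<q^{-1/2}$. There is an algebra behind each side. Reduced divisors correspond to the tensor algebra on one odd generator $y$, and all divisors to the exterior algebra. The second factor records the relation between the two, which is the primitive element $y^2$.

Westerland's structure theory for braided Hopf algebras \cite{We} involves a general form of this picture. The tensor algebra $T(V)$ of a finitely braided vector space differs from its Nichols algebra $\mB(V)$ by the Woronowicz ideal. That ideal is built by repeatedly killing primitives, and the primitives of $T(V)$ are top homology classes of finite covers of configuration spaces. The same two algebras appear in the arithmetic of Hurwitz spaces. The count of field extensions belongs to $T(V)$. Passing to $\mB(V)$ completes it, and the Woronowicz ideal contributes local terms which are small enough to sieve out. When $\mB(V)$ is finite dimensional, the completed count is again a rational function. This happens for the transpositions in $S_4$ and $S_5$, and gives our first result.

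\begin{intro}\label{main}
Let $d=4$ or $5$, and let $q$ be prime to $d!$. There is a finite set $A$ of algebraic numbers, depending only on $d$ and $q$, with the following property. For every global function field $K$ with constants $\F_q$ there are polynomials $p_\alpha$ such that, for all $\varepsilon>0$,
$$N_d(K,n)=\sum_{\alpha\in A}p_\alpha(n)\,\alpha^n+O_{K,\varepsilon}\Big(\big(d(d-1)+\varepsilon\big)^n q^{n/2}\Big).$$
Each $\alpha\in A$ has $|\alpha|=q^{\theta}$ with $\theta$ rational. The denominator of $\theta$ and the degree of $p_\alpha$ are bounded in terms of $d$ alone.
\end{intro}

In terms of the norm $Y=q^n$ of the discriminant, the error for quintic fields is
$$O\big(Y^{\frac12+\frac{\log 20}{\log q}+\varepsilon}\big),$$
whatever the genus of $K$. For quartic fields, $20$ is replaced by $12$.

The proof applies to other groups and other counting functions. Let $G$ be a finite group of order prime to $q$. An \emph{index function} is a map $a:G\to\{0,1,2,\dots,\infty\}$ which vanishes only at the identity, and which takes the same value on elements that generate conjugate subgroups. For a $G$-torsor $P$ over $K$, put $a(P)=\sum_v a(\gamma_v)\deg v$, where $\gamma_v$ generates an inertia group at $v$. With the convention $x^\infty=0$, define
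$$\Xi_G(x):=\sum_P \frac{x^{a(P)}}{|\Aut P|}.$$
Let $c=a^{-1}(1)$, and let $\mB$ be the Nichols algebra of the rack $c$ with constant cocycle $-1$ (see section \ref{nichols_sec}).

\begin{intro}\label{general}
Suppose that $\mB$ is finite dimensional, with top degree $\nu$. Put $C=\max(2|c|,\sqrt{2|G|})$. Then $\Xi_G$ extends to a meromorphic function on the disc $|x|<(C\sqrt q)^{-1}$. Its poles have order at most $\nu|G|^2$, and their reciprocals lie in a finite set $A(G,c,q)$ of algebraic numbers which does not depend on $K$. Each element of this set has absolute value $q^{w/2m}$ for integers $w$ and $1\le m\le \nu|G|^2$. The same holds if conditions are imposed on $P$ at finitely many places.
\end{intro}

The main step is a structure theorem for the behaviour of the completed count at a single place (Theorems \ref{structure_thm} and \ref{finite_thm}). It yields a denominator for $\Xi_G$ which is the determinant of a finite matrix. The place may be chosen freely, and comparing places of different degrees is what forces the exponents to be rational.

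We do not compute the set $A$ or the polynomials $p_\alpha$, some of which may vanish. The error term in Theorem \ref{main} is smaller than the main term only when $q>d^2(d-1)^2$. Section \ref{comparison_sec} discusses earlier work and the ideas that we take from it.

\section{Background and preliminary lemmas}

Throughout, $G$ is a finite group of order prime to $q$. The subset $c\subseteq G\setminus\{1\}$ is stable under conjugation and under powers prime to $|G|$. It need not generate $G$, and may be empty.

\subsection{Nichols algebras of rack type}\label{nichols_sec}

Let $V=\C c$, with braiding $\sigma(\gamma\otimes\gamma')=-\gamma'\otimes \gamma'^{-1}\gamma\gamma'$. The quantum symmetrizer $\mathbf S_n$ is the sum of the Matsumoto lifts to the braid group of all the elements of $S_n$. The Nichols algebra $\mB$ is the quotient of $T(V)$ by the Woronowicz ideal $\bigoplus_n\ker(\mathbf S_n)$; see \cite{We}. Write $h(t)=\sum_n \dim(\mB_n)t^n$ for its Hilbert series, and $\Tor_{j,m}$ for the degree $m$ part of $\Tor_j^{\mB}(\C,\C)$.

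\begin{lem}\label{alg_lem}
\begin{enumerate}
\item We have $\dim\mB_n\le|c|^n$ and $\sum_j\dim\Tor_{j,m}\le(2|c|)^m$. If $m\ge2$, then $\Tor_{j,m}=0$ for $j\le1$. Moreover
$$\sum_{j,m}(-1)^j\dim(\Tor_{j,m})\,t^m=1/h(t).$$
\item If $\mB$ is finite dimensional, so is the Nichols algebra of $c\cap G'$ for any subgroup $G'\le G$.
\item If $c$ is the set of transpositions in $S_d$ and $d\le5$, then $\mB$ is finite dimensional.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from the bar complex, since $\mB$ is generated by $V$. For the second, $\mathbf S_n$ preserves the tensor powers of $\C[c\cap G']$, so the smaller Nichols algebra embeds in $\mB$. The third part is known. The dimensions for $d=3,4,5$ are $12$, $576$ and $8294400$, the last being a machine computation; see \cite{FK,MS,Ve} and the table in \cite{GHV}.
\end{proof}

\subsection{Hurwitz stacks}

Let $X$ be the smooth projective curve with function field $K$, and $g$ its genus. For each place $v$, write $\F_v$ for the residue field and $q_v=|\F_v|$, and fix a function $z_v\in K$ with a simple zero at $v$.

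Let $\TT$ be the stack over $\F_q$ of $G$-torsors on $\Gm$. All of these are tame, so $\TT\simeq[\Hom(\mu_{|G|},G)/G]$, and restriction to the punctured disc at $0$ or at $\infty$ is an equivalence. Using $z_v$, we identify $\TT(\F_v)$ with the groupoid of $G$-torsors over $K_v$. (At the point $\infty$ of $\PP^1$ we use restriction from $\Gm$ instead.) For a function $\phi$ on a finite groupoid, we write
$$\int\phi(\tau)\,d\tau:=\sum_{[\tau]}\frac{\phi(\tau)}{|\Aut\tau|}.$$
The groupoid $\TT(\F_v)$ has at most $|G|^2$ isomorphism classes, and total mass at most $|G|$.

Let $S$ be a finite nonempty set of places, and put
$$U=X\setminus S,\qquad \deg S=\sum_{v\in S}\deg v,\qquad \TT_S=\prod_{v\in S}\Res_{\F_v/\F_q}\TT_{\F_v}.$$

\begin{defn}
The \emph{Hurwitz stack} $\Hur_n(U)$ classifies pairs $(D,P)$. Here $D\in\Conf_n(U)$, and $P$ is a $G$-torsor on $U\setminus D$ whose inertia at each point of $D$ is generated by an element of $c$. No condition is imposed at $S$.
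\end{defn}

Restricting $P$ to the punctured discs at $S$ gives a map
$$\pi:\Hur_n(U)\to\Conf_n(U)\times\TT_S.$$
It is representable because $S\neq\emptyset$, and it is finite \'etale by \cite[XIII]{SGA1}. In particular $\Hur_0(U)$, the stack of all $G$-torsors on $U$, is proper and \'etale over $\F_q$. For $U=\Gm$ we have $\TT_S=\TT\times\TT$. We call the coordinate at $0$ \emph{inner}, and the one at $\infty$ \emph{outer}. For $U=\A^1$ there is only an outer coordinate.

\subsection{Sheaves}

We use $\overline{\mathbb Q}_\ell$-sheaves with $\ell\nmid q$, and fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. All functors are derived, and $\Fr$ is the geometric Frobenius. We use the standard properties of perverse sheaves and weights from \cite{BBD}, and two results of Laumon. First, $\chi(Y,\FF)=\chi_c(Y,\FF)$ for constructible $\FF$ \cite{La1}. Second, the class of a complex in the Grothendieck group is determined by its trace functions over all finite extensions of $\F_q$ \cite[1.1.2]{La2}.

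The only stacks on which we put sheaves are products of a variety with a stack that is proper and \'etale over $\F_q$. Pushforward along the second factor is exact, and preserves perversity and weights. It commutes with extensions from open subsets of the variety, and acts on trace functions by $\int$.

\subsection{Factorization}

The next result is an algebraic form of van Kampen's theorem. Let $D_0=\sum m_v v$ be an effective divisor of degree $n$ on $X$, and let $\Sigma$ be the union of $S$ with its support. For $v\in\Sigma$, put $A_v=\Gm$ if $v\in S$, and $A_v=\A^1$ otherwise. The functions $z_v$ identify the henselization $B$ of $\Sym^nX$ at $D_0$ with the henselization of $\prod_{v\in\Sigma}\Res_{\F_v/\F_q}\Sym^{m_v}\A^1$ at the origin. Let $B^\circ\subseteq B$ be the preimage of $\Conf_n(U)$.

\begin{prop}\label{fact_prop}
Over $B^\circ$, there is an equivalence
$$\Hur_n(U)\;\simeq\;\Hur_0(X\setminus\Sigma)\times_{\TT_\Sigma}\prod_{v\in\Sigma}\Res_{\F_v/\F_q}\Hur_{m_v}(A_v).$$
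The last factor maps to $\TT_\Sigma$ by its outer coordinates, and the map to $\TT_S$ is given by its inner coordinates.
\end{prop}

\begin{proof}
Let $\overline B$ be the strict henselization, and $\DD\subset X_{\overline B}$ the universal divisor. Let $\eta$ be a geometric point of $\overline B$ lying over $B^\circ$. Push the stack of $G$-torsors forward along $U_\eta\setminus\DD_\eta\to X_{\overline B}$, and call its restriction to the closed fibre $\Psi$. By proper base change for ind-finite stacks \cite[VII.2.2.11]{Gi}, torsors on $U_\eta\setminus\DD_\eta$ are the same as global sections of $\Psi$.

Away from $\Sigma$, the stack $\Psi$ is just the stack of $G$-torsors, since smooth maps are locally $1$-aspherical for groups of order prime to $q$ \cite[XV.2.1]{SGA4}. A global section of $\Psi$ therefore consists of:
\begin{itemize}
\item a torsor on $(X\setminus\Sigma)_{\Fbar}$;
\item an object of the stalk $\Psi_y$, for each geometric point $y$ of $\Sigma$; and
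\item for each $y$, an isomorphism between the torsors which these two define on the punctured disc at $y$.
\end{itemize}

The stalk $\Psi_y$ and its map to torsors on the punctured disc depend only on the strict henselization of $X_{\overline B}$ at $y$, with its divisors. If $y$ lies over $v$, we may therefore use $z_v$ to compute them on $\PP^1$. Here $U$ is replaced by $A_v$, and $\DD$ by the image $\DD_y$ of the part of $\DD$ which specializes to $y$. Apply the description above to this situation, with $\Sigma=\{0,\infty\}$. The stalk at $\infty$ is $\TT(\Fbar)$, by Abhyankar's lemma. Torsors on $\Gm$ are equivalent to torsors on either punctured disc. Hence $\Psi_y$ is the groupoid of torsors on $(A_v)_\eta\setminus(\DD_y)_\eta$, and its map to the punctured disc is the outer coordinate.

The inertia at the points of $\DD_\eta$ and the restrictions to the punctured discs at $S$ can both be read off from the stalks $\Psi_y$. This gives the stated equivalence on the fibres over $\eta$. It is natural in $\eta$ and commutes with $\Aut(\overline B/B)$. Since both sides are proper and \'etale over $B^\circ$, it descends to $B^\circ$.
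\end{proof}

\section{Nichols sheaves}

\subsection{Definition and the product formula}

Let $\VV_n^U=\pi_*\overline{\mathbb Q}_\ell$. This is a local system with finite monodromy on $\Conf_n(U)\times\TT_S$.

\begin{defn}
The \emph{Nichols sheaf} $\NN_n^U$ is the intermediate extension of $\VV_n^U[n]$ to $\Sym^n(U)\times\TT_S$. It is pure of weight $n$.

A \emph{marking} assigns to each $v\in S$ one of the symbols $!$, $*$ or $!*$. Given a marking, extend $\NN_n^U$ across the divisors $\{D: D\text{ meets }v\}$ one at a time, using the indicated functor for each $v$. We write $\KK_n$ for the resulting sheaf on $\Sym^n(X)\times\TT_S$.
\end{defn}

Each of these open immersions is affine, so $\KK_n$ is perverse. There are four \emph{local models}. The first is $\NN_m:=\NN_m^{\A^1}$, on $\Sym^m(\A^1)\times\TT$. The others are the extensions of $\NN_m^{\Gm}$ to $\Sym^m(\A^1)\times\TT\times\TT$ by $!$, $*$ and $!*$. We denote these by $\Delta_m$, $\nabla_m$ and $L_m$, respectively.

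\begin{prop}\label{product_prop}
On an \'etale neighbourhood of $D_0$ with trivial residue field extension, $\KK_n$ is obtained as follows. Form the external product, over the geometric points of $\Sigma$, of the local models in degrees $m_v$. Use $\NN$ outside $S$, and $\Delta$, $\nabla$ or $L$ in $S$ according to the marking. Pull back along $\Hur_0(X\setminus\Sigma)\to\TT_\Sigma$ in the outer coordinates, and push forward along $\Hur_0(X\setminus\Sigma)$.

In particular, $\KK_n$ does not depend on the order of the extensions.
\end{prop}

\begin{proof}
Proposition \ref{fact_prop} gives this description of $\VV_n^U$ over $B^\circ$, and it spreads out to an \'etale neighbourhood. The three extension functors are \'etale local. They commute with external products, and with the pullback and pushforward in the statement. Finally, the divisor of those $D$ which contain a given geometric point of $S$ is locally pulled back from the corresponding factor of the product.
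\end{proof}

Frobenius permutes the geometric points over $v$ cyclically. Its trace on the corresponding factors of the external product is the trace of $\Fr^{\deg v}$ on one of them. Here we normalize all sheaves so that the local systems $\VV$ lie in degree $0$.

\subsection{Comparison with the Nichols algebra}

The name is justified by a theorem of Kapranov and Schechtman, which identifies $j_!\to j_*$ with the quantum symmetrizer. We need the following consequence; see \cite[\S3.3]{KS}, and also \cite[\S1.3]{ETW}.

\begin{thm}[\cite{KS}]\label{ks_thm}
Let $\VV$ be the local system on $\Conf_m(\C)$ given by the Hurwitz action of the braid group on $c^m$. The stalk at $m\cdot0$ of the intermediate extension of $\VV[m]$ to $\Sym^m(\C)$ has cohomology in degree $-j$ of dimension $\dim\Tor_{j,m}$.\footnote{Conventions differ by dualizing $V$ or inverting its braiding. Neither changes $h(t)$ or Lemma \ref{alg_lem}.}
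\end{thm}

After choosing a primitive $|G|$th root of unity, geometric points of $\TT$ are represented by elements $\gamma\in G$. Over $\C$, the local system in the theorem is the direct sum over $\gamma\in G$ of the restrictions $\VV_m^{\A^1}|_\gamma$. We transport this to characteristic $p$ as follows.

\begin{lem}\label{lift_lem}
Let $\tau$ be a geometric point of $\TT_S$. The dimensions of the groups $H_c^j(\Sym^nU_{\Fbar},\NN_n^U|_\tau)$ are the same as those for a complex curve of genus $g$ with $\deg S$ punctures and the corresponding monodromies.
\end{lem}

\begin{proof}
Lift $X$, the points of $S$ and their local coordinates to the Witt vectors $W$ of $\Fbar$. The Hurwitz cover lifts to a finite \'etale cover of $\Conf_n(U_W)$. Let $\VV$ be the resulting local system, pulled back to the ordered configuration space and shifted by $n$. Write $j$ for the inclusion of that space in $U^n$, and $u$ for the inclusion $U^n\subset X^n$. The groups in question are the $S_n$-invariants in the cohomology of
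$$u_!j_{!*}\VV=\operatorname{im}\big(u_!j_!\VV\to u_!j_*\VV\big),$$
because finite pushforward commutes with intermediate extension.

Blow up the diagonals of $X^n$ and their intersections with the divisors at $S$, in order of increasing dimension \cite{FM,Li}. This gives a compactification of the ordered configuration space which is smooth over $W$, and whose boundary is a relative normal crossings divisor. The local system $\VV$ is tame along the boundary, by Abhyankar's lemma. Each of $u_!j_!\VV$ and $u_!j_*\VV$ is the proper pushforward of an extension of $\VV$ which is by $*$ along some boundary components and by $!$ along the others. Such extensions commute with base change and are locally acyclic over $W$ \cite[XIII.2.1.11]{SGA7}.

So the nearby cycles functor carries each of these two sheaves on the generic fibre to its namesake on the special fibre. That functor is exact on perverse sheaves \cite[4.5]{Il}, so it does the same for the image. The result follows from proper base change.
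\end{proof}

\begin{defn}
For $\tau\in\TT(\F_v)$, let $f_m(\tau)$ be the trace of $\Fr^{\deg v}$ on the stalk of $\NN_m[-m]$ at $(m\cdot0,\tau)$. The \emph{local weight} at $v$ is
$$w_v(\tau):=\sum_{m\ge0}f_m(\tau)\,x^{m\deg v}.$$
\end{defn}

\begin{prop}\label{weight_prop}
The function $f_0$ is the indicator function of the unramified torsors, and $f_1$ is that of the torsors with inertia generated by an element of $c$. For $m\ge2$,
$$|f_m(\tau)|\le(2|c|)^m\,q_v^{m/2-1}.$$
\end{prop}

\begin{proof}
The cases $m=0$ and $1$ follow from the definition of $\Hur_m(\A^1)$. In general, the sheaf $\NN_m|_\tau$ is geometrically equivariant for the contracting action $z\mapsto\lambda^{|G|}z$ of $\Gm$. So its stalk at the origin is its global cohomology \cite{Sp}. It is also geometrically self-dual, so this is dual to its compactly supported cohomology. By Lemma \ref{lift_lem} and Theorem \ref{ks_thm}, the stalk has dimension at most $\dim\Tor_{j,m}$ in degree $-j$. By purity, the weights in that degree are at most $m-j$. Now apply Lemma \ref{alg_lem}, which gives $j\ge2$.
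\end{proof}

The terms with $m\ge2$ are the contribution of the Woronowicz ideal and its syzygies. The factor $q_v^{-1}$ in their bound is what will allow us to sieve them out.

\subsection{A vanishing theorem}

For a geometric point $\tau$ of $\TT_S$, put
$$\chi_n(\tau):=\chi_c(\Sym^nU_{\Fbar},\NN_n^U|_\tau).$$
Let $b=2g-1+\deg S$ be the first Betti number of $U$.

\begin{prop}\label{vanishing_prop}
Suppose that $S$ contains at least two places.
\begin{enumerate}
\item If a marking uses both $!$ and $*$, then $H^j(\Sym^nX_{\Fbar},\KK_n|_\tau)=0$ for $j\ne0$. If in addition it does not use $!*$, then $H^0$ has dimension $\chi_n(\tau)$.
\item We have $\chi_n(\tau)\ge0$, and $\sum_n\chi_n(\tau)t^n$ is bounded coefficientwise by $|G|^b\,h(t)^{b-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{product_prop}, we may take a place $v$ marked $!$ to be the last one at which we extend. The cohomology is then the compactly supported cohomology of a perverse sheaf on the affine variety $\Sym^n(X\setminus v)$, so it vanishes for $j<0$. Taking a place marked $*$ last instead, it is the ordinary cohomology of a perverse sheaf on an affine variety, so it vanishes for $j>0$. By Laumon's theorem, extensions by $!$ and by $*$ do not change the Euler characteristic. This proves the first part, and shows that $\chi_n(\tau)\ge0$.

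For the bound we may work over $\C$, by Lemma \ref{lift_lem}. Choose one puncture, and sum over all its possible monodromies $\gamma\in G$, keeping the others fixed. By positivity, it is enough to bound this sum.

Consider a divisor $\sum m_iy_i$ on $U$. A torsor on $U\setminus\{y_i\}$, framed at each puncture of $U$ and with the fixed monodromies, is specified by $b$ elements of $G$ together with arbitrary monodromies around the $y_i$. The $b$ elements correspond to the $2g$ handle loops and to $\deg S-1$ paths from the chosen puncture to the others. By Proposition \ref{product_prop} and Theorem \ref{ks_thm}, the stalk of our direct sum of sheaves at this divisor has Euler characteristic
$$|G|^b\prod_i e_{m_i},\qquad\text{where }\ \sum_m e_mt^m=1/h(t).$$
Integrate this function over the symmetric powers of $U$ with respect to the Euler characteristic. The generating function of the results is
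$$|G|^b\Big(\sum_m e_mt^m\Big)^{\chi(U)}=|G|^b\,h(t)^{b-1}.\qedhere$$
\end{proof}

\section{A structure theorem at a puncture}

\subsection{Composition factors}

\begin{defn}
Let $M_k$ (resp.\ $M'_k$) be the direct sum, with multiplicities, of the composition factors of $\Delta_k$ (resp.\ $\nabla_k$) which are supported over the point $k\cdot0$. We regard these as semisimple local systems on $\TT\times\TT$.
\end{defn}

Now let $(X,S)$ be arbitrary, and suppose that $S$ contains a rational point, which we call $0$. Write $\Delta_n^U$, $\nabla_n^U$ and $L_n^U$ for the three extensions of $\NN_n^U$ to $\Sym^n(U\cup0)\times\TT_S$.

Let $M$ be a sheaf on $\TT\times\TT$, and $\FF$ a sheaf on the product of a variety with $\TT_S$. We define their \emph{convolution} $M\star\FF$ as follows. Identify the outer coordinate of $M$ with the coordinate of $\FF$ at $0$, take the tensor product, and push forward along that coordinate. The inner coordinate of $M$ becomes the new coordinate at $0$. The unit for convolution is $M_0=M'_0=\VV_0^{\Gm}$.

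\begin{thm}\label{structure_thm}
Embed $\Sym^{n-k}(U\cup0)$ in $\Sym^n(U\cup0)$ by adding $k\cdot0$. Then the semisimplifications of $\Delta_n^U$ and $\nabla_n^U$ are, respectively,
$$\bigoplus_{k=0}^n M_k\star L^U_{n-k}\qquad\text{and}\qquad\bigoplus_{k=0}^n M'_k\star L^U_{n-k}.$$
\end{thm}

\begin{proof}
The two cases are identical, so we treat $\Delta$. Let $Z_k\cong\Sym^{n-k}U$ be the locus of divisors which contain $0$ with multiplicity exactly $k$. Say that a simple perverse sheaf has \emph{level} $k$ if its support lies generically over $Z_k$. The composition factors of an \'etale pullback of such a sheaf have the same level. Let $\FF_k$ be the direct sum of the composition factors of $\Delta_n^U$ of level $k$.

Take a point $D_0=k\cdot0+D'$ of $Z_k$ over a finite extension of $\F_q$. Apply Proposition \ref{product_prop} to both $D_0$ and $D'$; the set $\Sigma$ is the same for the two. We find that near $D_0$, the sheaf $\Delta_n^U$ is $\Delta_k\star\NN^U_{n-k}$, where we take the external product in the divisor variables.

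A composition series for $\Delta_k$ filters this sheaf, with quotients $\GG\star\NN^U_{n-k}$ for the composition factors $\GG$ of $\Delta_k$. Each quotient is the intermediate extension of a local system on a dense open subset of $\operatorname{supp}(\GG)\times\Sym^{n-k}U$. Its composition factors near $D_0$ therefore have level $k$ if $\GG$ is supported over $k\cdot0$, and smaller level otherwise. Thus $\FF_k$ and $M_k\star\NN^U_{n-k}$ have the same composition factors near $D_0$, and so the same trace function over $D_0$.

It follows that $\FF_k|_{Z_k}$ and $M_k\star\NN_{n-k}^U$ have the same class in the Grothendieck group. Both are semisimple: for the second, note that $M_k\star\VV^U_{n-k}$ is a semisimple local system. Hence they are isomorphic. Finally, $\FF_k$ is the intermediate extension of its restriction to $Z_k$, which is $M_k\star L^U_{n-k}$.
\end{proof}

\subsection{Finiteness}

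From now on we assume that $\mB$ is finite dimensional, with top degree $\nu$.

\begin{thm}\label{finite_thm}
If $n>\nu$, then $M_n=M'_n=0$.
\end{thm}

\begin{proof}
Apply Theorem \ref{structure_thm} to $U=\PP^1\setminus\{0,1,\infty\}$. Restrict to a geometric point $\tau$ of $\TT_S$, and take Euler characteristics over $\Sym^n(U\cup0)$. Both $\Delta_n^U$ and $\nabla_n^U$ give $\chi_n(\tau)$. Since $b=2$, Proposition \ref{vanishing_prop} bounds this by $|G|^2\dim\mB_n=0$.

Each summand $M_k\star L_{n-k}^U$ has non-negative Euler characteristic. Indeed, its restriction to $\tau$ is a direct summand of a finite sum of sheaves $L^U_{n-k}|_{\tau'}$. After extending these by $!$ at $1$ and by $*$ at $\infty$, their cohomology lies in degree $0$, by Proposition \ref{vanishing_prop}.

So every summand has Euler characteristic zero. The summand with $k=n$ is supported at a point, so $M_n\star\VV_0^U=0$. Now take the coordinate at $1$ to be the trivial torsor. Then $\VV_0^U$ is the pushforward of the constant sheaf from the stack of torsors on $\Gm$ trivialized at $1$, and so contains the unit $\VV_0^{\Gm}$ as a direct summand. Hence $M_n=0$. The same argument applies to $M_n'$.
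\end{proof}

\begin{cor}\label{weight_cor}
There is a constant $w_0\ge0$ such that $\nabla_m$ has weights at most $m+w_0$, for every $m$.
\end{cor}

\begin{proof}
Only finitely many of the mixed sheaves $M'_k$ are nonzero, so we may choose $w_0$ such that each $M'_k$ has weights at most $k+w_0$. Since $L_{m-k}$ is pure of weight $m-k$, the claim follows from Theorem \ref{structure_thm}.
\end{proof}

\subsection{Transfer operators}

Fix $e\ge1$. A sequence $(\FF_m)$ of complexes on $\TT\times\TT$ defines an operator on $\C[[x]]$-valued functions on $\TT(\F_{q^e})$, by
$$\phi\;\longmapsto\;\Big(\tau'\mapsto\sum_m(-1)^mx^{em}\int\phi(\tau)\,\tr\big(\Fr^e,(\FF_m)_{\tau,\tau'}\big)\,d\tau\Big).$$
Here $\tau$ is the inner coordinate and $\tau'$ the outer one.

Write $\sM_e$ and $\sM'_e$ for the operators defined by $(M_m)$ and $(M'_m)$. By Theorem \ref{finite_thm}, these are matrices of size at most $|G|^2$ whose entries are polynomials in $x^e$ of degree at most $\nu$. Write $\sL_e$ and $\sN_e$ for the operators defined by the stalks of $L_m$ and $\nabla_m$ at $m\cdot0$. All four operators are the identity when $x=0$. We put
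$$\delta_e(x):=\det\sM'_e.$$

\begin{prop}\label{operator_prop}
We have $\sN_e=\sM_e^{-1}\sM'_e$.
\end{prop}

\begin{proof}
Take traces at $n\cdot0$ in Theorem \ref{structure_thm}, with $U=\Gm$. The stalk of $\Delta_n$ there is zero for $n>0$. We obtain $\sL_e\sM_e=1$ and $\sL_e\sM'_e=\sN_e$.
\end{proof}

We have little control over the zeros of any one of the polynomials $\delta_e$. Their common zeros, however, are very restricted.

\begin{prop}\label{zeros_prop}
There is a finite set $A(G,c,q)$ of algebraic numbers such that if $\delta_e(x_0)=0$ for all sufficiently large $e$, then $x_0^{-1}\in A(G,c,q)$. Each element of this set has absolute value $q^{w/2m}$ for integers $w$ and $1\le m\le\nu|G|^2$.
\end{prop}

\begin{proof}
Choose $e_0$ with $q^{e_0}\equiv1$ modulo $|G|$. Over $\F_{q^{e_0}}$, the stack $\TT$ is the disjoint union of the classifying stacks of the centralizers of representatives for the conjugacy classes of $G$. Let $\rho_1,\dots,\rho_r$ be the irreducible representations of these centralizers; note that $r\le|G|^2$. Over this field,
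$$M'_k=\bigoplus_{i,j}(\rho_i^\vee\boxtimes\rho_j)\otimes E_{k,i,j}$$
for certain Frobenius modules $E_{k,i,j}$. Since $M'_k$ is mixed, the eigenvalues of $\Fr^{e_0}$ on them are Weil numbers.

Let $e$ be a multiple of $e_0$. The characters of the $\rho_i$ form an orthonormal basis for the functions on $\TT(\F_{q^e})$. In this basis, $\sM'_e$ has entries $\sum_k(-1)^k\tr(\Fr^e,E_{k,i,j})\,x^{ek}$, and the terms with $k=0$ form the identity matrix. Expanding the determinant gives
$$\delta_e(x)=1+\sum_{s}\pm\big(\Lambda_s\,x^{e_0m_s}\big)^{e/e_0}.$$
Here the finite index set, the signs, the integers $1\le m_s\le\nu r$ and the $q^{e_0}$-Weil numbers $\Lambda_s$ do not depend on $e$.

Geometric progressions with distinct nonzero ratios are linearly independent. So if this expression vanishes at $x_0$ for all large multiples $e$ of $e_0$, the term $1$ must cancel against another term, and $\Lambda_s\,x_0^{e_0m_s}=1$ for some $s$. Take $A(G,c,q)$ to be the set of all $\alpha$ with $\alpha^{e_0m_s}=\Lambda_s$ for some $s$.
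\end{proof}

\begin{exmp}
Let $G$ have order two, so that $\mB$ is an exterior algebra and $\nu=1$. The operators are diagonal in the basis of characters $\omega$ of $K_v^\times/K_v^{\times2}$, where $\deg v=e$. If $\omega$ is unramified, then $\sM_e$ acts on it by $1-\omega(z_v)x^e$, and $\sM'_e$ by $1-\omega(z_v)q^ex^e$. If $\omega$ is ramified, both act by $1$. Thus $\delta_e=1-q^{2e}x^{2e}$. The common zeros are $\pm1/q$, which are the poles in the count of quadratic extensions.
\end{exmp}

\section{The completed count}

For a $\C[[x]]$-valued function $\phi$ on $\TT_S(\F_q)=\prod_{u\in S}\TT(\F_u)$, define
$$Z_S(\phi):=\sum_P\frac{\phi(P_S)}{|\Aut P|}\prod_{u\notin S}w_u(P_u).$$
The sum is over all $G$-torsors $P$ over $K$, and $P_u$ is the restriction of $P$ to $K_u$. This is a well defined power series, since $w_u(P_u)$ is divisible by $x^{\deg u}$ when $P$ is ramified at $u$.

The next result says that $Z_S(\phi)$ is rational, with a denominator which does not depend on $S$, and with a numerator which grows slowly with $S$.

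\begin{prop}\label{completed_prop}
Suppose that $S$ contains at least two places, and let $v\in S$ have degree $e$. There are polynomials $R_S(\tau,x)$, for $\tau\in\TT_S(\F_q)$, such that for all $\phi$,
$$Z_S(\phi)=\int\big((\sM'_e)^{-1}\sM_e\,\phi\big)(\tau)\,R_S(\tau,x)\,d\tau.$$
Here the operators act on the coordinate at $v$. With $t=q^{1/2}|x|$, we have
$$|R_S(\tau,x)|\le q^{ew_0/2}\,\big(|G|\,h(t)\big)^{2g-1+\deg S}.$$
\end{prop}

\begin{proof}
Mark $v$ with $*$, and the other places of $S$ with $!$. Define
$$R_S(\tau,x):=\sum_n(-1)^n\tr\big(\Fr,H^0(\Sym^nX_{\Fbar},\KK_n|_\tau)\big)\,x^n.$$
By Proposition \ref{vanishing_prop}, there is no cohomology in other degrees, and $R_S$ is a polynomial. The Grothendieck--Lefschetz formula expresses the coefficient of $x^n$ as the sum of the traces of $\KK_n[-n]$ at $(D_0,\tau)$, over all effective divisors $D_0$ of degree $n$.

Proposition \ref{product_prop} computes each such trace as a sum over torsors $P$ on $X\setminus\Sigma$, weighted by $1/|\Aut P|$, of a product of local traces. Multiply by a function $\psi(\tau)$, integrate over $\tau$, and sum over $D_0$. Since $f_0$ vanishes on ramified torsors, we may let $P$ run over all torsors over $K$. A place $u\notin S$ then contributes $w_u(P_u)$. At a place marked $!$, only the multiplicity $0$ contributes, and it acts on $\psi$ by the identity operator. The place $v$ acts on $\psi$ by $\sN_e$. Therefore
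$$\int\psi(\tau)\,R_S(\tau,x)\,d\tau=Z_S(\sN_e\psi).$$
Put $\psi=\sN_e^{-1}\phi$ and use Proposition \ref{operator_prop} to obtain the first claim.

For the bound, use Proposition \ref{product_prop} again. Every stalk of $\KK_n$ is a direct summand of a sum of tensor products of stalks of local models. The models $\NN_m$ and $\Delta_m$ have weights at most $m$. At most $e$ of the factors are of the form $\nabla_m$, and these have weights at most $m+w_0$, by Corollary \ref{weight_cor}. So $\KK_n$ has weights at most $n+ew_0$, and by Deligne's theorem \cite[3.3.1]{De} so does its $H^0$. Hence
$$|R_S(\tau,x)|\le q^{ew_0/2}\sum_n\chi_n(\tau)\,t^n.$$
We conclude by Proposition \ref{vanishing_prop}, as $h(t)\ge1$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{general}}

\begin{proof}[Proof of Theorem \ref{general}]
For $\tau\in\TT(\F_u)$ with inertia generated by $\gamma$, put $W_u(\tau)=x^{a(\gamma)\deg u}$. If a local condition is imposed at $u$, multiply $W_u$ by its indicator function. Then
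$$\Xi_G(x)=\sum_P\frac{1}{|\Aut P|}\prod_uW_u(P_u).$$

Fix any place $v$, of degree $e$. Let $S_0$ be a finite set of at least two places which contains $v$ and all the places where conditions are imposed. For $u\notin S_0$, write $W_u=w_u+\epsilon_u$. By Proposition \ref{weight_prop}, $\epsilon_u$ is divisible by $x^{2\deg u}$. Expanding the product over $u\notin S_0$ gives an identity of formal power series
\begin{equation}\label{sieve}
\Xi_G(x)=\sum_T Z_{S_0\cup T}\Big(\bigotimes_{u\in S_0}W_u\otimes\bigotimes_{u\in T}\epsilon_u\Big),
\end{equation}
where $T$ runs over the finite sets of places disjoint from $S_0$.

Fix $t<1/C$, and let $|x|\le tq^{-1/2}$. Then $t<1$ and $2|c|t<1$, so $h(t)\le(1-|c|t)^{-1}\le2$. Proposition \ref{weight_prop} gives
$$|\epsilon_u(\tau)|\le q_u^{-1}\Big(t^{2\deg u}+\sum_{m\ge2}\big(2|c|\,t^{\deg u}\big)^m\Big)\le\Big(1+\frac{4|c|^2}{1-2|c|t}\Big)\,q_u^{-1}\,t^{2\deg u}.$$
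Since $\TT(\F_u)$ has mass at most $|G|$, we get $\int|\epsilon_u|\le\kappa\,q_u^{-1}t^{2\deg u}$, with $\kappa$ independent of $u$.

Now multiply (\ref{sieve}) by $\delta_e(x)$. The matrix $\delta_e\cdot(\sM'_e)^{-1}\sM_e$ has polynomial entries, and does not depend on $T$. By Proposition \ref{completed_prop}, the term indexed by $T$ becomes a holomorphic function, bounded by
$$\kappa'\prod_{u\in T}\kappa\,q_u^{-1}\big(2|G|\,t^2\big)^{\deg u},$$
with $\kappa'$ independent of $T$. There are $O(q^k)$ places of degree $k$, and $2|G|t^2<1$. So the sum of these bounds over all $T$ is the convergent product
$$\kappa'\prod_{u\notin S_0}\Big(1+\kappa\,q_u^{-1}\big(2|G|\,t^2\big)^{\deg u}\Big).$$
We conclude that $\delta_e(x)\,\Xi_G(x)$ is the Taylor series of a holomorphic function on the disc $|x|<(C\sqrt q)^{-1}$.

Thus $\Xi_G$ is meromorphic on this disc. Its poles have order at most $\nu|G|^2$, since $\delta_e$ is a polynomial in $x^e$ of at most that degree, with constant term $1$. The place $v$ was arbitrary, and $K$ has places of every sufficiently large degree. So each pole is a zero of $\delta_e$ for all large $e$, and Proposition \ref{zeros_prop} completes the proof.
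\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\gamma\in S_d$, let $a(\gamma)$ be $d$ minus the number of cycles of $\gamma$. All ramification is tame, so $a(P)$ is the degree of the discriminant of the degree $d$ \'etale algebra associated to $P$. The set $c=a^{-1}(1)$ consists of the transpositions.

Let $\Gamma_K$ be the absolute Galois group of $K$. For a subgroup $G\le S_d$, the series $|G|\,\Xi_G(x)$ is the sum of $x^{a(\varphi)}$ over all continuous homomorphisms $\varphi:\Gamma_K\to G$. The fields counted by $N_d(K,n)$ correspond to conjugacy classes of surjections $\Gamma_K\to S_d$, and each class has $d!$ elements. M\"obius inversion on the lattice of subgroups gives
$$\sum_nN_d(K,n)\,x^n=\frac1{d!}\sum_{G\le S_d}\mu(G,S_d)\,|G|\,\Xi_G(x).$$

By Lemma \ref{alg_lem}, Theorem \ref{general} applies to every term. For each of them,
$$C\le\max\big(d(d-1),\sqrt{2\cdot d!}\,\big)=d(d-1).$$
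Let $A$ be the union of the sets $A(G,c\cap G,q)$. Subtract the principal parts at the poles in the disc $|x|<(d(d-1)\sqrt q)^{-1}$. The theorem then follows from Cauchy's estimate on the circle of radius $\big((d(d-1)+\varepsilon)\sqrt q\,\big)^{-1}$.
\end{proof}

Giving the index the value $\infty$ outside the transpositions, the same proof counts the quartic and quintic fields with squarefree discriminant.

The Fomin--Kirillov algebras, which are closely related to $\mB$, are infinite dimensional for $d\ge6$ \cite{AAHLRV}, and our method stops at $d=5$. Finite dimensionality entered only through Theorem \ref{finite_thm} and the degree bound on $R_S$. This leads us to ask:

\begin{ques}
Does $\Xi_G$ continue meromorphically to a disc of radius $(C\sqrt q)^{-1}$, with $C$ independent of $q$, for every finite group $G$? For $S_4$ and $S_5$, which elements of $A$ have $p_\alpha\ne0$?
\end{ques}

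\section{A comparison with earlier work}\label{comparison_sec}

Over $\mathbb Q$, the main terms for quartic and quintic fields are due to Bhargava \cite{Bh4,Bh5}. They were extended to global fields of characteristic other than $2$ in \cite{BSW}. The first power savings over $\mathbb Q$ were obtained in \cite{BBP} for quartic fields and in \cite{ST5} for quintic fields, with error exponents close to $1$. The secondary term of exponent $5/6$ for cubic fields was established in \cite{BST,TT}. For quartic fields, lower order terms are suggested by Yukie's study of the Shintani zeta function \cite{Yu}, and Shankar and Tsimerman \cite{ST4} have proved a term of exponent $5/6$ in the smoothed count. All of these arguments start from parametrizations by prehomogeneous vector spaces. They give explicit coefficients, which we do not. To our knowledge, no earlier result gives an expansion with error exponent near $1/2$ for quartic or quintic fields, over any global field.

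Over $\F_q(t)$ with $q$ large, there is a second approach, through the homology of Hurwitz spaces. Ellenberg, Tran and Westerland \cite{ETW} used quantum shuffle algebras to prove the upper bound in the weak Malle conjecture. Landesman and Levy \cite{LL} obtained asymptotics from homological stability, and Ma \cite{Ma2} has used sharp stability ranges to bound the secondary terms for $S_d$-fields. These results apply to many more groups than ours. A stable range, however, isolates the main term and bounds the rest. Theorem \ref{main} shows that all the terms, down to nearly the square root, have a rigid form, and it does so over a base of any genus.

The sheaves $\NN_n$ come from Kapranov and Schechtman \cite{KS}. In \cite[\S1.3]{ETW} it is asked whether their trace functions define Dirichlet series with good analytic properties. Proposition \ref{completed_prop} gives an answer over function fields when $\mB$ is finite dimensional. Ma \cite{Ma1} has related the weight filtration for Hurwitz spaces to a filtration of the quantum shuffle algebra, with particular attention to finite dimensional Nichols algebras. That paper also proves a comparison between characteristic zero and characteristic $p$ which is close to Lemma \ref{lift_lem}.

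Theorem \ref{structure_thm} is modelled on the work of Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}. There, for small quantum groups, the sheaves $\Delta$, $\nabla$ and $L$ correspond to Verma modules, dual Verma modules and simple modules. In those terms, Theorem \ref{finite_thm} says that Verma modules have finite length. We have argued with Euler characteristics instead, so as to keep track of Frobenius.

Finally, for quadratic characters, Diaconu and Pa\c sol \cite{DP} completed multiple Dirichlet series by imposing conditions on Frobenius weights, and Sawin \cite{Sa} constructed such completions from perverse sheaves. The plan of continuing a completed series and then sieving back to squarefree divisors, using a Lindel\"of-type bound for its twists, appears in \cite{DT}. The identity (\ref{sieve}) and Proposition \ref{completed_prop} carry out that plan for non-abelian covers.

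\end{document}
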